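\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\title{The sign of the height pairing on CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

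\begin{document}

\begin{abstract}
We consider the arithmetic form of the Hodge standard conjecture, which prescribes the sign of the Beilinson--Bloch height pairing, for abelian varieties with complex multiplication over number fields. In every codimension we prove the expected inequality, in its non-strict form, on the part of Hodge level at most three. The condition on the level is automatic in codimension two. The inequality comes from the positivity of N\'eron--Tate heights on large powers of the variety, together with an estimate for integrals of Vandermonde determinants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge standard conjecture has a counterpart over number fields, due to Beilinson \cite{Bei} and to Gillet and Soul\'e \cite{GS94}, in which the height pairing takes the place of the intersection product. We prove that this pairing has the expected sign on the motives of Hodge level at most three cut out from CM abelian varieties. This includes cycles that are not algebraically trivial, whose heights are not given by the N\'eron--Tate pairing on points.

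For CM motives over finite fields the question of the sign has been settled in stages. Ancona treated abelian fourfolds \cite{Anc}. Ancona and Marmora found the signature modulo $4$ in any dimension, by decomposing the motive under the CM action and computing Hilbert symbols \cite{AM}. The whole signature is now given by a theorem of Milne \cite{Mil02}, combined with the recent proof of the Hodge conjecture for CM abelian varieties \cite{OAI}; see \cite{Mil26}. Neither method applies to heights. They are real numbers with no known rational structure, so they have no Hilbert symbols, and there is no complex variety to which the spectrum of a ring of integers could be lifted.

Over number fields, the case of divisors is the index theorem of Faltings and Hriljac \cite{Fal,Hri}, extended by Moriwaki and by Yuan and Zhang \cite{Mor,YZ}. K\"unnemann constructed the pairing for all abelian varieties and studied the conjectures of Lefschetz and Hodge type in this setting \cite{Ku94,Ku95,Ku01}. In codimension two, most of the work concerns the Gross--Schoen and Ceresa cycles of a curve. Zhang turned the positivity of their heights into a lower bound for the self-intersection of the dualising sheaf \cite{Zh}. Bounds with smaller constants were proved by de Jong and Wilms \cite{dJ,Wil}. Gao and Zhang proved positivity for the curves of large height in a dense open subset of the moduli space \cite{GZ}. See also \cite{Gu} for generalised Ceresa cycles.

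\begin{definition}\label{def:intro}
Let $A$ be an abelian variety of dimension $g$ over $\Qbar$, let $L$ be a symmetric ample class and let $1\leq n\leq (g+1)/2$. Write $\CH^n_{(1)}(A)$ for the summand of the Chow group on which $[m]^*$ acts by $m^{2n-1}$ for all integers $m$. This is the Chow group of the motive $\mathfrak h^{2n-1}(A)$, and its elements are homologically trivial. A class $z\in\CH^n_{(1)}(A)$ is \emph{primitive} if $L^{g-2n+2}\cdot z=0$. For $z$ with real coefficients we put
\[q_{A,L,n}(z)=(-1)^n\langle L^{g-2n+1}\cdot z,\,z\rangle,\]
where $\langle\ ,\ \rangle$ is the height pairing of Beilinson and Bloch \cite{Bei,Blo}.
\end{definition}

\begin{conj}[Beilinson's Hodge index conjecture]\label{conj}
The form $q_{A,L,n}$ is positive definite on primitive classes.
\end{conj}

A Hodge structure has \emph{level at most three} if $h^{p,q}=0$ whenever $|p-q|>3$. When $A$ has complex multiplication, the largest Hodge substructure of $H^{2n-1}(A,\QQ)$ with this property defines a direct summand of $\CH^n_{(1)}(A)$, see Definition \ref{def:level}. We say that the cycles in this summand have level at most three.

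\begin{theorem}\label{thm:intro}
Let $A$ be a CM abelian variety over $\Qbar$ and let $L$ be any symmetric ample class.
\begin{enumerate}
\item For every $n$, the form $q_{A,L,n}$ is positive semidefinite on the primitive classes of level at most three.
\item In particular, $q_{A,L,2}$ is positive semidefinite on all primitive classes.
\end{enumerate}
\end{theorem}

In codimension three, the only summand left out is the one generated by $H^{5,0}$. Part (2) gives Zhang's conjectural lower bound for every curve with CM Jacobian, see Corollary \ref{cor:curves}.

Here is the outline of the argument. As in \cite{Anc,AM}, the CM action splits the motive into pieces of rank one, and the height becomes a sum of one real number for each piece. Let $S$ be one of these numbers. Under the hypothesis on the level, the piece is a Tate twist of a product of three pieces of degree one. This moves the problem to an effective one-cycle $Z$ on a product $B=B_1\times B_2\times B_3$ of CM abelian varieties.

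The only positivity that we use is that of the N\'eron--Tate height of $Z^N\subset B^N$ with respect to $N+1$ nef divisors. For the divisors that we choose, this height consists of terms of two kinds. Those of the first kind are indexed by one factor of $B^N$ and involve the height of $Z$ itself, over which we have no control. Those of the second kind are indexed by two factors and are multiples of $S$. We need the second kind to dominate, with the right sign.

Complex multiplication allows us to write nef divisors with complex coefficients. We take these coefficients from a Vandermonde matrix built on $N$ points of the Riemann sphere. The coefficients of $S$ are then products of three Vandermonde determinants, and one choice of phases gives all of them the same sign. After averaging over the $N$ points we find
\[S\geq -C\,N^{-1/4},\]
where $C$ does not depend on $N$. Hence $S\geq0$.

Products of Vandermonde determinants over the parts of a partition are familiar in physics, from the wave functions of Kalmeyer--Laughlin, Haldane and Shastry \cite{KL,Hal,Sha}. Girvin and MacDonald observed that correlations of Laughlin wave functions decay slowly once the phases are removed \cite{GM}. These ideas suggested the construction, but we use no result from those papers.

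\begin{remark}
We do not prove Conjecture \ref{conj} in full. We do not show that a class of height zero vanishes, and we say nothing about level five or more, or about abelian varieties without complex multiplication. For $n\geq3$ the proof uses the main theorem of the preprint \cite{OAI}. Part (2) is independent of it, see Remark \ref{rem:indep}.
\end{remark}

\subsection*{Organisation of the paper}
Section \ref{s:conv} fixes the notation and states the results on cycles that we quote. In Section \ref{s:main} we formulate the inequality for a piece of rank one and derive Theorem \ref{thm:intro}. Section \ref{s:heights} expresses the heights in question through N\'eron--Tate heights of subvarieties. Section \ref{s:red} reduces the problem to one-cycles on a product of three factors. The nef divisors are constructed in Section \ref{s:vdm}, and the average is estimated in Section \ref{s:int}. The short Section \ref{s:proof} concludes.

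\section{Conventions}\label{s:conv}

\subsection{Cycles and cohomology}
Abelian varieties are defined over $\Qbar\subset\CC$. Chow groups $\CH^p(A)$ and singular cohomology groups $H^m(A)$ have complex coefficients. A bar denotes conjugation of the coefficients, and a class is \emph{real} if it is fixed by it. We write $\ii=\sqrt{-1}$ and omit Tate twists, so that real cycles have real cohomology classes and $\ii\,x\bar x$ is semipositive when $x$ has type $(1,0)$. External products are denoted by $\boxtimes$.

We use Beauville's decomposition $\CH^p(A)=\bigoplus_s\CH^p_{(s)}(A)$, where $[m]^*$ acts on $\CH^p_{(s)}(A)$ by $m^{2p-s}$ \cite{Bea}. We call $s$ the \emph{index}, and write $Z_{(s)}$ for the components of a cycle $Z$.

\subsection{Distinguished cycles}\label{sb:dist}
A cohomology class is \emph{algebraic} if it is a complex linear combination of cycle classes. Homological and numerical equivalence agree on our abelian varieties \cite{Lie}. Hence O'Sullivan's theorem \cite{OS} takes the following form. \emph{The cycle class map has a section $\alpha\mapsto[\alpha]$ on algebraic classes which is defined over $\QQ$, is a homomorphism of graded rings, and commutes with pull-back and push-forward along homomorphisms of abelian varieties.} In particular $[\alpha]$ has index $0$.

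For an algebraic class $\gamma$ on $A\times B$, a cycle $z$ on $A$ and a class $y\in H^*(B)$, put
\[\gamma_*z=\mathrm{pr}_{B*}([\gamma]\cdot \mathrm{pr}_A^*z),\qquad \gamma^*y=\mathrm{pr}_{A*}(\gamma\cdot \mathrm{pr}_B^*y).\]
The operator $\gamma_*$ preserves the index, and $\gamma\mapsto\gamma_*$ respects composition. Thus every identity between algebraic correspondences in cohomology holds for their actions on Chow groups.

\subsection{Complex multiplication}\label{sb:cm}
For a CM abelian variety $A$, choose a product $E$ of CM fields in $\mathrm{End}(A)\otimes\QQ$ over which $H^1(A,\QQ)$ is free of rank one. On a product of abelian varieties we take the product of these algebras. Fix a Galois CM field $F\subset\CC$ containing the images of all the algebras considered. Put $G=\Gal(F/\QQ)$, and let $c\in G$ be complex conjugation.

The space $H^1(A)$ has a basis of eigenvectors $x_\tau$, indexed by the homomorphisms $\tau\colon E\to F$, with $\overline{x_\tau}=x_{c\tau}$. Define $\varphi_\tau\colon G\to\{\pm1\}$ by setting $\varphi_\tau(\sigma)=1$ exactly when $x_{\sigma\tau}$ has Hodge type $(1,0)$. Giving $x_\tau$ the degree $\varphi_\tau$, we obtain a grading of the cohomology ring
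\[H^m(A)=\bigoplus_\varphi H^m(A)_\varphi .\]
Here $\varphi\colon G\to\ZZ$ satisfies $\varphi(c\sigma)=-\varphi(\sigma)$ and $\varphi(\sigma)\equiv m \pmod 2$. The \emph{level} of $\varphi$ is $\max_\sigma|\varphi(\sigma)|$.

The space $H^m(A)_\varphi$ has Hodge type $(p,q)$ with $p-q=\varphi(1)$, and its conjugate is $H^m(A)_{-\varphi}$. An automorphism of $\CC$ inducing $\sigma\in G$ carries it to $H^m(A)_{\varphi(\,\cdot\,\sigma)}$. Two facts follow. First, $H^{2r}(A)_0$ is the complex span of the Hodge classes, as in \cite{Poh}. Second, the sum $H^m(A)_{\leq3}$ of the $H^m(A)_\varphi$ with $\varphi$ of level at most three is the complexification of the largest Hodge substructure of level at most three.

\begin{theorem}[\cite{OAI}, see also {\cite[Theorem 2.1]{Mil26}}]\label{thm:hodge}
Every rational Hodge class on a complex CM abelian variety is a rational linear combination of cycle classes.
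\end{theorem}

A cycle over $\CC$ specialises to a cycle over $\Qbar$ with the same class. So the algebraic classes of degree $2r$ on $A$ are exactly the elements of $H^{2r}(A)_0$.

\subsection{Heights}\label{sb:heights}
Over a large enough number field $K$, a CM abelian variety $A$ extends to an abelian scheme $\cA$ over $\mathcal O_K$ \cite{ST}. We enlarge $K$ so that the cycles and homomorphisms under discussion are defined over it. We use the arithmetic Chow ring $\widehat{\CH}{}^*(\cA)$ of \cite{GS90}, and we divide the arithmetic degree $\adeg$ by $[K:\QQ]$.

Let $z$ and $z'$ be homologically trivial cycles whose codimensions add up to $\dim A+1$. Their height $\langle z,z'\rangle$ is the arithmetic intersection number of any two extensions to $\widehat{\CH}{}^*(\cA)$ which have zero curvature and are numerically trivial on the closed fibres. It is extended bilinearly to complex coefficients. For cycles of index $1$, such extensions are provided by Lemma \ref{lem:lift}.

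\section{Main statements}\label{s:main}

We attach a real number to each piece of rank one of the motive, and state its positivity as Theorem \ref{thm:main}. The results announced in the introduction are then deduced from the Hodge--Riemann relations. In this section $A$ is a CM abelian variety of dimension $g$.

\begin{definition}\label{def:S}
Let $\xi\in H^{2k+1}(A)_\varphi$. The class
\[\Pi_\xi=\ii^{\varphi(1)}\,\xi\boxtimes\bar\xi\]
belongs to $H^{4k+2}(A\times A)_0$, so it is algebraic. For a real cycle $z\in\CH^{g-k}_{(1)}(A)$ we put
\[S_\xi(z)=\langle (\Pi_\xi)_*z,\,z\rangle .\]
This number is real, by Proposition \ref{prop:funct}.
\end{definition}

\begin{theorem}\label{thm:main}
If $\varphi$ has level at most three, then $S_\xi(z)\geq0$ for every $\xi\in H^{2k+1}(A)_\varphi$ and every real $z\in\CH^{g-k}_{(1)}(A)$.
\end{theorem}

\noindent The proof occupies Sections \ref{s:heights} to \ref{s:proof}.

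\begin{definition}\label{def:level}
Let $\pi_{\leq3}$ be the projector of $H^*(A)$ onto $H^{2n-1}(A)_{\leq3}$ given by the grading of \ref{sb:cm}. It is a rational Hodge class on $A\times A$, hence algebraic. A cycle $z\in\CH^n_{(1)}(A)$ has \emph{level at most three} if $(\pi_{\leq3})_*z=z$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Put $m=2n-1$. The K\"unneth projector $\pi^m$ onto $H^m(A)$ is a polynomial in $[2]^*$ which takes the value $1$ at $2^m$. By \ref{sb:dist}, it acts as the identity on $\CH^n_{(1)}(A)$. For $n=2$ we have $\pi_{\leq3}=\pi^m$, so (2) follows from (1).

Let $z$ be real, primitive and of level at most three. Let $\pi_{\mathrm{prim}}$ be the projector onto the primitive part of $H^m(A)$. By the hard Lefschetz theorem, $\pi^m-\pi_{\mathrm{prim}}=\beta\circ L^{g-m+1}$ for some Hodge class $\beta$. Therefore $z$ is fixed by $\pi_{\mathrm{prim}}$, and hence by $\pi=\pi_{\leq3}\circ\pi_{\mathrm{prim}}$.

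Since $L\in H^2(A)_0$, the image $P$ of $\pi$ in cohomology is the sum of its intersections $P_\varphi$ with the spaces $H^m(A)_\varphi$. These are orthogonal for the pairing $\int_A x\,\bar x'\,L^{g-m}$. By the Hodge--Riemann relations, the Hermitian form
\[(x,x')\longmapsto(-1)^{n-1}\,\ii^{\varphi(1)}\int_A x\,\bar x'\,L^{g-m}\]
is positive definite on $P_\varphi$. Choose an orthonormal basis of each $P_\varphi$. Call the resulting vectors $x_a\in P_{\varphi_a}$, and put
\[\xi_a=L^{g-m}\,\bar x_a\in H^{2g-m}(A)_{-\varphi_a}.\]
The operator $L^{g-m}\circ\pi$ sends $x$ to $\sum_a(-1)^{n-1}\ii^{\varphi_a(1)}\bigl(\int_Ax\,\xi_a\bigr)\bar\xi_a$. As $\varphi_a(1)$ is odd, we have $\ii^{\varphi_a(1)}=-\ii^{-\varphi_a(1)}$. So the class of this operator on $A\times A$ is
\[(-1)^{n-1}\sum_a\ii^{\varphi_a(1)}\,\xi_a\boxtimes\bar\xi_a=(-1)^n\sum_a\Pi_{\xi_a}.\]
Applying both sides to $z$ and pairing with $z$, we obtain
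\[q_{A,L,n}(z)=\sum_aS_{\xi_a}(z).\]
Every term is non-negative by Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:curves}
Let $X$ be a smooth projective curve of genus $g\geq3$ over a number field, with semistable reduction, whose Jacobian has complex multiplication over $\Qbar$. Then the canonical Gross--Schoen cycle of $X$ has non-negative height. Equivalently,
\[\omega_a^2\ \geq\ \frac{2g-2}{2g+1}\,\sum_v\varphi(X_v)\log N(v),\]
where $\omega_a$ is the admissible dualising sheaf, and the local invariants $\varphi(X_v)$ and weights $\log N(v)$ are those of \cite{Zh}.
\end{cor}

\begin{proof}
Embed $X$ in its Jacobian $J$ by means of a class $e$ such that $(2g-2)e$ is canonical, and let $z\in\CH^2_{(1)}(J)$ be the Fourier transform of $X_{(1)}$. By \cite[\S1.5]{Zh}, the cycle $z$ is primitive for the principal polarisation $L$, and the height of the canonical Gross--Schoen cycle is a positive multiple of $q_{J,L,2}(z)$. By \cite[Theorem 1.3.1]{Zh}, that height equals $\frac{2g+1}{2g-2}\omega_a^2-\sum_v\varphi(X_v)\log N(v)$. Now apply Theorem \ref{thm:intro}(2).
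\end{proof}

\section{From Beilinson--Bloch to N\'eron--Tate}\label{s:heights}

The purpose of this section is to write $S_\xi(z)$ as an arithmetic intersection number and to compare it with heights of effective cycles. The lifts constructed first are those of \cite{Ku94}; we include the argument because it is short.

Let $A$ be a CM abelian variety of dimension $g$. Denote by $\CH^p_{\mathrm{Ar}}(\cA)$ the complexification of the group of classes in $\widehat{\CH}{}^p(\cA)$ whose curvature is translation invariant on every complex fibre. These groups form a ring. They are stable under pull-back by homomorphisms and under push-forward by the projections of a product.

\begin{lemma}\label{lem:lift}
Let $s\in\{0,1\}$.
\begin{enumerate}
\item Every $z\in\CH^p_{(s)}(A)$ has a unique lift $\hat z\in\CH^p_{\mathrm{Ar}}(\cA)$ with $[2]^*\hat z=2^{2p-s}\hat z$.
\item The space $\CH^p_{\mathrm{Ar}}(\cA)$ is the sum of the generalised eigenspaces of $[2]^*$. If $x$ lifts a cycle $Z$, its component for the eigenvalue $2^{2p-s}$ is $\widehat{Z_{(s)}}$.
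\item These lifts commute with pull-back by homomorphisms and with push-forward by projections. They commute with products when one of the factors has index $0$.
\item For $z$ and $z'$ of index $1$ we have $\langle z,z'\rangle=\adeg(\hat z\cdot\hat z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction to the generic fibre is surjective, because every cycle has a Green current with harmonic curvature. An element of its kernel is the sum of a vertical cycle and of a class $(0,\eta)$, where $\eta$ is a smooth form and $dd^c\eta$ is invariant. An exact invariant form is zero. So, modulo the images of $\partial$ and $\bar\partial$, the form $\eta$ is invariant of type $(p-1,p-1)$, and $[2]^*$ multiplies it by $2^{2p-2}$.

On an abelian variety over a finite field, $[2]^*$ acts by $2^{2r}$ on the rational Chow group of codimension $r$ \cite{Ku93}. Hence it also multiplies vertical cycles by $2^{2p-2}$. Thus $[2]^*$ is the scalar $2^{2p-2}$ on the kernel. With Beauville's decomposition, this gives (1) and (2).

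The uniqueness in (1) implies (3). For the projection $\mathrm{pr}\colon A\times B\to A$, one uses the identity $\mathrm{pr}_*[2]^*=2^{2\dim B}[2]^*\mathrm{pr}_*$.

Finally, $[2]^*$ acts by $2^{2p}$ on invariant forms of type $(p,p)$ and on cycles of codimension $p$ in a closed fibre. If $s=1$, the curvature of $\hat z$ and its restrictions to the closed fibres must therefore vanish. This proves (4).
\end{proof}

For an algebraic class $\alpha$, we write $\hat\alpha$ for the lift of $[\alpha]$.

\begin{prop}\label{prop:funct}
We have $S_\xi(z)=\adeg\bigl(\hat\Pi_\xi\cdot(\hat z\boxtimes\hat z)\bigr)$, and this number is real. Moreover, let $B$ be a CM abelian variety, let $\delta$ be a real algebraic class on $A\times B$, and let $y\in H^*(B)_\varphi$ be a class of odd degree such that $\delta^*y=\xi$. Then
\[S_\xi(z)=S_y(\delta_*z).\]
\end{prop}

\begin{proof}
The first formula follows from Lemma \ref{lem:lift} and the projection formula. Since $\xi$ has odd degree and $\varphi(1)$ is odd, the conjugate of $\Pi_\xi$ is its transpose. Hence $S_\xi(z)$ is real.

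As $\delta$ is real and of even degree, we have $(\delta\boxtimes\delta)^*\Pi_y=\Pi_\xi$. On the model of $A\times B\times A\times B$, consider the degree of the product of the pull-backs of $\hat z\boxtimes\hat z$, $\hat\delta\boxtimes\hat\delta$ and $\hat\Pi_y$. Pushing forward to $A\times A$ shows that it equals $S_\xi(z)$. Pushing forward to $B\times B$ shows that it equals $S_y(\delta_*z)$.
\end{proof}

\begin{definition}
Let $W$ be a cycle of dimension $r$ on $A$, with real coefficients. Let $\widetilde W\in\CH^{g-r}_{\mathrm{Ar}}(\cA)$ be its Zariski closure, equipped with a Green current $g_W$ which has invariant curvature and vanishes on all invariant forms. For an algebraic class $\alpha\in H^{2r+2}(A)$, put
\[h(\alpha\,|\,W)=\adeg(\hat\alpha\cdot\widetilde W).\]
\end{definition}

Such a current is obtained from any Green current with invariant curvature by subtracting its harmonic projection. Because $g_W$ vanishes on the curvature of $\hat\alpha$, the number $h(\alpha\,|\,W)$ is the height of the closure of $W$ with respect to $\hat\alpha$, in the sense of \cite{BGS}.

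\begin{prop}\label{prop:NT}
Let $W$ be as above, and let $Z$ be a one-cycle with real coefficients on a CM abelian variety $B$.
\begin{enumerate}
\item If $W$ is effective and $D_0,\dots,D_r$ are real nef divisor classes, then $h(D_0\cdots D_r\,|\,W)\geq0$.
\item For algebraic classes $\alpha\in H^{2r+2}(A)$, $\alpha'\in H^{2r+4}(A)$ and $\theta\in H^2(B)$, we have
\[h(\alpha\boxtimes\theta\,|\,W\times Z)=\deg(\theta\cdot Z)\,h(\alpha\,|\,W),\qquad h(\alpha'\boxtimes1\,|\,W\times Z)=0.\]
\item For $y\in H^3(B)_\varphi$, we have $h(\Pi_y\,|\,Z\times Z)=S_y(Z_{(1)})$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By multilinearity and continuity, we may suppose that the $D_j$ are classes of symmetric ample line bundles. Then $\hat D_j$ is the class of the rigidified extension of the bundle with its cubical metric, which is relatively ample and has positive curvature. Multiply the metrics by a small constant, so that a power of each bundle is generated by sections of norm at most one. Cutting successively by such sections shows that effective cycles have non-negative height for the new metrics, as in \cite[\S3.2]{BGS}. For the original metrics, this gives a constant $C$ such that
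\[h(D_0\cdots D_r\,|\,W)\geq-C\sum_j\deg\Bigl(W\cdot\prod_{l\neq j}D_l\Bigr)\]
for all effective $W$. Replacing $W$ by $[m]_*W$ multiplies the left side by $m^{2r+2}$ and the right side by $m^{2r}$. Let $m$ tend to infinity.

(2) The class $\widetilde W\boxtimes\widetilde Z$ is given by the closure of $W\times Z$ and the current $g_W\boxtimes\delta_Z+\omega_W\boxtimes g_Z$, where $\omega_W$ is the curvature of $\widetilde W$. This current vanishes on invariant forms. Hence $\widetilde{W\times Z}=\widetilde W\boxtimes\widetilde Z$. The first identity is now the projection formula. The second holds because $\hat\alpha'\cdot\widetilde W$ has codimension $g+2$ on $\cA$, and so is zero.

(3) Put $b=\dim B$. The isogeny $[2]\times\mathrm{id}$ has degree $2^{2b}$, and its pull-back multiplies $\hat\Pi_y$ by $2^3$. So the bilinear form $\Psi(x,x')=\adeg(\hat\Pi_y\cdot(x\boxtimes x'))$ satisfies
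\[\Psi([2]^*x,x')=2^{2b-3}\,\Psi(x,x'),\]
and likewise in the second variable. It therefore depends only on the components of $x$ and $x'$ for the eigenvalue $2^{2(b-1)-1}$. By Lemma \ref{lem:lift}(2), this component of $\widetilde Z$ is $\widehat{Z_{(1)}}$. We conclude by Proposition \ref{prop:funct}.
\end{proof}

\section{Reduction to three factors}\label{s:red}

This section is the only place where the level matters. Writing a CM Hodge structure in terms of CM types is a known device, used by Hazama and Abdulali for the generalised Hodge conjecture \cite{Haz,Abd}.

\begin{definition}\label{def:triple}
A \emph{CM triple} is a product $B=B_1\times B_2\times B_3$ of CM abelian varieties, with non-zero classes $y_f\in H^1(B_f)_{\varphi_f}$ for $f=1,2,3$. We view these classes on $B$ and put
\[y=y_1y_2y_3,\qquad\varepsilon_f=\ii^{\varphi_f(1)},\qquad\theta_f=\varepsilon_f\,y_f\bar y_f .\]
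Each $\theta_f$ is a non-zero semipositive real class in $H^2(B)_0$, hence a nef divisor class.
\end{definition}

\begin{prop}\label{prop:red}
Let $\xi$ and $z$ be as in Theorem \ref{thm:main}. There are a CM triple $B$ and an effective one-cycle $Z$ on $B$, with real coefficients, such that
\[S_\xi(z)=S_y(Z_{(1)})\qquad\text{and}\qquad\deg(\theta_f\cdot Z)>0\quad\text{for }f=1,2,3.\]
\end{prop}

\begin{proof}
The function $\varphi$ takes its values in $\{\pm1,\pm3\}$. For one $\sigma$ in each pair $\{\sigma,c\sigma\}$, write $\varphi(\sigma)$ as a sum of three signs, and take the opposite signs at $c\sigma$. This gives $\varphi=\varphi_1+\varphi_2+\varphi_3$, where each set $\varphi_f^{-1}(1)$ is a CM type of $F$. Let $B_f$ be an abelian variety over $\Qbar$ of this CM type. Let $y_f\in H^1(B_f)$ be an eigenvector for the inclusion $F\subset\CC$. Then $y_f\in H^1(B_f)_{\varphi_f}$, and $y\in H^3(B)_\varphi$.

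Let $y^\vee$ be the product of the basis vectors of $H^1(B)$ other than $y_1,y_2,y_3$, scaled so that $\int_By^\vee y=1$. It lies in $H^*(B)_{-\varphi}$. Its conjugate is divisible by $y_1$, so $\int_B\overline{y^\vee}\,y=0$. The class $\gamma=\xi\boxtimes y^\vee$ lies in $H^*(A\times B)_0$, and is algebraic by Theorem \ref{thm:hodge}. Thus $\delta=\gamma+\bar\gamma$ is a real algebraic class with $\delta^*y=\xi$. The class $w=\delta_*z$ is a real one-cycle of index $1$, and Proposition \ref{prop:funct} gives $S_\xi(z)=S_y(w)$.

Represent $w$ as a difference $Z'-Z''$ of effective real cycles. Let $C$ be a complete intersection curve of very ample divisors, and put
\[Z=Z'+[-1]_*Z''+C+[-1]_*C.\]
Since $[-1]$ acts by $-1$ in index $1$, we have $Z_{(1)}=w$. Since $\theta_f$ is non-zero and semipositive, we have $\deg(\theta_f\cdot Z)\geq\deg(\theta_f\cdot C)>0$.
\end{proof}

\section{Nef divisors and Vandermonde determinants}\label{s:vdm}

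We fix a CM triple $B$ and an effective one-cycle $Z$ as in Proposition \ref{prop:red}. For $\{f,f',f''\}=\{1,2,3\}$, put
\[d_f=\deg(\theta_f\cdot Z)>0,\qquad t_f=h(\theta_{f'}\theta_{f''}\,|\,Z)\geq0,\qquad S=S_y(Z_{(1)}).\]
Our goal is a family of linear inequalities between $S$ and the $t_f$. It depends on an integer $r\geq2$ and on
\[N=3r-1\]
points of the unit sphere $\Sigma\subset\CC^2$.

\subsection{Divisors on $B^N$}\label{sb:div}
Write $y_{f,i}$ for the pull-back of $y_f$ by the $i$-th projection of $B^N$, and put
\[P^f_{ij}=\varepsilon_f\,y_{f,i}\,\bar y_{f,j}\qquad(1\leq i,j\leq N).\]
These classes lie in $H^2(B^N)_0$, so they are complex combinations of divisor classes. The class $P^f_{ii}$ is the pull-back of $\theta_f$. For $u\in\CC^N$, the class
\[D^f(u)=\sum_{i,j}u_i\bar u_jP^f_{ij}=\varepsilon_f\Bigl(\sum_iu_iy_{f,i}\Bigr)\overline{\Bigl(\sum_iu_iy_{f,i}\Bigr)}\]
is real and semipositive. It is therefore a nef divisor class.

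On $B^2$, the permutation which turns $y_{1,1}y_{2,1}y_{3,1}\bar y_{1,2}\bar y_{2,2}\bar y_{3,2}$ into $\prod_fy_{f,1}\bar y_{f,2}$ is odd. Hence $P^1_{12}P^2_{12}P^3_{12}=-\Pi_y$, and Proposition \ref{prop:NT}(3) gives
\begin{equation}\label{eq:theta}
h(P^1_{12}P^2_{12}P^3_{12}\,|\,Z\times Z)=-S.
\end{equation}

\subsection{Determinants}\label{sb:det}
For $v=(a,b)$ and $v'=(a',b')$ in $\Sigma$, put $[v,v']=ab'-a'b$. For points $v_l=(a_l,b_l)$, the homogeneous Vandermonde determinant is
\[\Delta(v_1,\dots,v_m)=\det\bigl(a_l^{k-1}b_l^{m-k}\bigr)_{1\leq k,l\leq m}=\prod_{l<l'}[v_{l'},v_l].\]
Fix $v=(v_1,\dots,v_N)\in\Sigma^N$. For an ordered subset $J$ of $\{1,\dots,N\}$, write $\Delta(J)$ for the determinant of the corresponding points. Its absolute value does not depend on the order. We define two kinds of sums. The first is
\[\mathsf A_f(v)=\sum_{(J_1,J_2,J_3)}|\Delta(J_1)\Delta(J_2)\Delta(J_3)|^2 .\]
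It runs over the triples of subsets with $r$ elements which cover $\{1,\dots,N\}$ and for which $J_f$ is disjoint from the other two. Those two then have exactly one common element. The second is
\[\mathsf B(v)=\sum_{i\neq j}\ \sum_{(I_1,I_2,I_3)}\ \prod_{f=1}^3|\Delta(I_f\cup\{i\})|\,|\Delta(I_f\cup\{j\})| .\]
Here $(i,j)$ is an ordered pair, and $(I_1,I_2,I_3)$ is an ordered partition of the complement of $\{i,j\}$ into three subsets with $r-1$ elements.

\begin{prop}\label{prop:key}
For every $v\in\Sigma^N$, we have
\[\sum_{f=1}^3d_ft_f\,\mathsf A_f(v)+S\,\mathsf B(v)\geq0.\]
\end{prop}

\begin{proof}
By continuity we may assume that $[v_i,v_j]\neq0$ for $i\neq j$. Put $R_i=\prod_{l\neq i}[v_i,v_l]$. Choose complex numbers $\lambda_{f,i}$ of absolute value one, subject to
\begin{equation}\label{eq:phase}
\lambda_{1,i}\lambda_{2,i}\lambda_{3,i}\,R_i=|R_i|\qquad(1\leq i\leq N).
\end{equation}
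For $1\leq k\leq r$, let $u^{f,k}\in\CC^N$ have coordinates $\lambda_{f,i}\,a_i^{k-1}b_i^{r-k}$. The class
\[\eta_\lambda=\prod_{f=1}^3\prod_{k=1}^rD^f(u^{f,k})\]
is a product of $3r=N+1$ nef divisor classes. By Proposition \ref{prop:NT}(1),
\begin{equation}\label{eq:pos}
h(\eta_\lambda\,|\,Z^N)\geq0.
\end{equation}
We shall compute the mean of the left side over all $\lambda$ satisfying \eqref{eq:phase}.

Expanding in the exterior algebra, we find
\[\prod_{k=1}^rD^f(u^{f,k})=\sum_{J,J'}\Bigl(\prod_{i\in J}\lambda_{f,i}\prod_{j\in J'}\bar\lambda_{f,j}\Bigr)\Delta(J)\overline{\Delta(J')}\ P^f_{j_1j'_1}\cdots P^f_{j_rj'_r}.\]
The sum is over pairs of subsets with $r$ elements. We have ordered them as $J=(j_1,\dots,j_r)$ and $J'=(j'_1,\dots,j'_r)$, and the summand does not depend on these orders. Thus $\eta_\lambda$ is a sum of algebraic monomials, indexed by the systems $(J_f,J'_f)_{f=1,2,3}$. For such a system, put
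\[q_{f,i}=\mathbf 1_{J_f}(i)-\mathbf 1_{J'_f}(i),\qquad e_i=\sum_f\bigl(\mathbf 1_{J_f}(i)+\mathbf 1_{J'_f}(i)\bigr).\]
The integer $e_i$ is the degree of the monomial on the $i$-th factor, and $\sum_ie_i=2N+2$.

The coefficient of the monomial depends on $\lambda$ through $\prod_{f,i}\lambda_{f,i}^{q_{f,i}}$. For each $i$, the triple $(\lambda_{f,i})_f$ ranges over a coset of the torus of unit triples with product one. So the mean of the coefficient is zero unless $q_{1,i}=q_{2,i}=q_{3,i}$ for all $i$, and in that case the coefficient is constant. When this common value is $0$, the degree $e_i$ is even. When it is $\pm1$, we have $e_i=3$. If some $e_i$ is zero, the monomial has height zero on $Z^N$, by Proposition \ref{prop:NT}(2). In the remaining monomials all the $e_i$ are at least $2$, and there are two cases.

\emph{First case: one $e_i$ is $4$ and the others are $2$.} Then $J_f=J'_f$ for all $f$, and $(J_1,J_2,J_3)$ occurs in exactly one of the sums $\mathsf A_f(v)$. The coefficient is $|\Delta(J_1)\Delta(J_2)\Delta(J_3)|^2$. The monomial is the external product of one class $\theta_{f'}\theta_{f''}$, of $r$ classes $\theta_f$, and of $r-1$ copies of each of $\theta_{f'}$ and $\theta_{f''}$. By Proposition \ref{prop:NT}(2), its height is
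\[(d_1d_2d_3)^{r-1}\,d_ft_f.\]

\emph{Second case: two of the $e_i$ are $3$ and the others are $2$.} As $\sum_iq_{f,i}=0$, there is an ordered pair $(i,j)$ with $q_{f,i}=1$ and $q_{f,j}=-1$ for all $f$. Then $J_f=I_f\cup\{i\}$ and $J'_f=I_f\cup\{j\}$, for a partition $(I_1,I_2,I_3)$ as in $\mathsf B(v)$. Order $I_f$ in the same way in both sets, and put $i$ and $j$ last. The monomial is
\[P^1_{ij}P^2_{ij}P^3_{ij}\ \prod_f\prod_{l\in I_f}P^f_{ll}.\]
By Proposition \ref{prop:NT}(2) and \eqref{eq:theta}, its height is $-(d_1d_2d_3)^{r-1}S$.

We have $\Delta(J_f)=\Delta(I_f)\prod_{l\in I_f}[v_i,v_l]$, and similarly for $J'_f$. Since the $I_f$ partition the complement of $\{i,j\}$,
\[\prod_f\prod_{l\in I_f}[v_i,v_l]=\frac{R_i}{[v_i,v_j]},\qquad\prod_f\prod_{l\in I_f}[v_j,v_l]=\frac{R_j}{[v_j,v_i]}.\]
These products do not depend on the partition, which is the reason for using Vandermonde determinants. By \eqref{eq:phase}, the coefficient of the monomial is
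\[\prod_f|\Delta(I_f)|^2\cdot\frac{|R_i|\,|R_j|}{[v_i,v_j]\,\overline{[v_j,v_i]}}
=-\prod_f|\Delta(I_f)|^2\cdot\frac{|R_i|\,|R_j|}{|[v_i,v_j]|^2}
=-\prod_f|\Delta(J_f)|\,|\Delta(J'_f)|.\]
This minus sign cancels the one in the height of the monomial.

Adding the two cases, the mean of $h(\eta_\lambda\,|\,Z^N)$ is
\[(d_1d_2d_3)^{r-1}\Bigl(\sum_fd_ft_f\,\mathsf A_f(v)+S\,\mathsf B(v)\Bigr).\]
It is non-negative by \eqref{eq:pos}, and the $d_f$ are positive.
\end{proof}

\section{Integration over the sphere}\label{s:int}

We now show that, on average over $v$, the sum $\mathsf B(v)$ is much larger than the sums $\mathsf A_f(v)$. All integrals are taken for the invariant probability measure on powers of $\Sigma$. The evaluation of the moments below goes back to Kostlan's computation for Gaussian matrices \cite{Kos}.

For $x,x'\in\Sigma$, put
\[\rho(x,x')=\int_{\Sigma^{r-1}}|\Delta(w,x)|\,|\Delta(w,x')|\,dw,\]
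where $(w,x)$ stands for $(w_1,\dots,w_{r-1},x)$. For $s\geq0$, put
\[M(s)=\int_{\Sigma^{r-1}}|\Delta(w)|^2\prod_{l=1}^{r-1}|[x,w_l]|^s\,dw.\]
The group $\mathrm{SU}(2)$ preserves the bracket and acts transitively on $\Sigma$, so $M(s)$ does not depend on $x$. Note that $\rho(x,x)=M(2)$.

\begin{lemma}\label{lem:rho}
There is an absolute constant $\kappa>0$ such that
\[\iint\rho(x,x')\,dx\,dx'\geq\kappa\,r^{-1/4}\,M(2)\qquad\text{for all }r\geq2.\]
\end{lemma}

\begin{proof}
Put $Q(w)=\int_\Sigma\prod_l|[x,w_l]|\,dx$. By the Cauchy--Schwarz inequality,
\[\iint\rho=\int|\Delta(w)|^2Q(w)^2\,dw\geq\frac{\bigl(\int|\Delta(w)|^2Q(w)\,dw\bigr)^2}{\int|\Delta(w)|^2\,dw}=\frac{M(1)^2}{M(0)}.\]

To compute $M(s)$, take $x=(0,1)$, so that $|[x,(a,b)]|=|a|$. The functions $a^{k-1}b^{r-1-k}$, for $1\leq k\leq r-1$, are orthogonal on $\Sigma$ for the weight $|a|^s$. Moreover $|a|^2$ is uniformly distributed on $[0,1]$. Expanding $\Delta(w)$ and its conjugate gives
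\begin{align*}
M(s)&=(r-1)!\prod_{k=1}^{r-1}\int_0^1t^{k-1+s/2}(1-t)^{r-1-k}\,dt\\
&=(r-1)!\prod_{k=1}^{r-1}\frac{\Gamma(k+s/2)\,\Gamma(r-k)}{\Gamma(r+s/2)}.
\end{align*}
Put $\gamma_k=\Gamma(k+\frac12)^2/\bigl(\Gamma(k)\Gamma(k+1)\bigr)$. We have $0<\gamma_k\leq1$, because $\Gamma$ is logarithmically convex. Therefore
\[\frac{M(1)^2}{M(0)\,M(2)}=\gamma_r^{-(r-1)}\prod_{k=1}^{r-1}\gamma_k\ \geq\ \prod_{k=1}^{r-1}\gamma_k .\]
Stirling's formula gives $\log\gamma_k=-\frac1{4k}+O(k^{-2})$. So the logarithm of the last product is $-\frac14\log r+O(1)$.
\end{proof}

\begin{prop}\label{prop:ratio}
The integral $\int\mathsf A_f(v)\,dv$ is positive and independent of $f$, and
\[\int\mathsf B(v)\,dv\ \geq\ \kappa^3\,r^{1/4}\int\mathsf A_f(v)\,dv.\]
\end{prop}

\begin{proof}
The sum $\mathsf A_f$ has $N!/\bigl(r!\,(r-1)!^2\bigr)$ terms. In each of them, fix the point shared by $J_{f'}$ and $J_{f''}$. The three determinants then depend on disjoint sets of variables, and the square of the absolute value of each has integral $M(2)$. Hence
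\[\int\mathsf A_f=\frac{N!}{(r-1)!^3}\cdot\frac{M(2)^3}{r}.\]
The sum $\mathsf B$ has $N!/(r-1)!^3$ terms. In each of them, fix $v_i$ and $v_j$. Integration over the points of $I_f$ gives $\rho(v_i,v_j)$, for each $f$. By Jensen's inequality and Lemma \ref{lem:rho},
\[\int\mathsf B=\frac{N!}{(r-1)!^3}\iint\rho^3\ \geq\ \frac{N!}{(r-1)!^3}\,\kappa^3\,r^{-3/4}M(2)^3.\qedhere\]
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Given $\xi$ and $z$, choose a CM triple $B$ and an effective cycle $Z$ by Proposition \ref{prop:red}. With the notation of Section \ref{s:vdm}, we have $S_\xi(z)=S$. Integrate the inequality of Proposition \ref{prop:key} over $\Sigma^N$, and divide by $\int\mathsf B$. By Proposition \ref{prop:ratio},
\[S\ \geq\ -\frac{d_1t_1+d_2t_2+d_3t_3}{\kappa^3\,r^{1/4}}\qquad\text{for all }r\geq2.\]
The numbers $S$, $d_f$ and $t_f$ depend only on the triple and on $Z$. Letting $r$ tend to infinity gives $S\geq0$. \qed

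\begin{remark}\label{rem:indep}
Theorem \ref{thm:hodge} is not needed for Theorem \ref{thm:intro}(2) or for Corollary \ref{cor:curves}. To see this, choose $E$ stable under the Rosati involution of $L$, so that $L$ is a combination of the classes $x_\tau\bar x_\tau$. Refine the grading of \ref{sb:cm} on the powers of $A$, by giving $x_\tau$ the degree $\tau$ in the abelian group generated by the symbols $\tau$ with the relations $\tau+c\tau=0$. A monomial of degree zero for this grading is, up to sign, a product of classes $x_{\tau,i}\bar x_{\tau,j}$. It is algebraic by the Lefschetz theorem on $(1,1)$-classes.

The projectors of Section \ref{s:main} have degree zero for the refined grading, and $\beta$ can be taken of degree zero. Take the $x_a$ homogeneous. For $n=2$, the degree of each $\xi_a$ has the form $\tau_1+\tau_2+\tau_3$. In Proposition \ref{prop:red} we may then take $B_f=A$ and $y_f=x_{\tau_f}$, and the classes $\Pi_{\xi_a}$ and $\gamma$ have degree zero as well. Sections \ref{s:vdm} and \ref{s:int} use only divisor classes.
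\end{remark}

\end{document}
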